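\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\dfn}[1]{\textbf{\emph{#1}}}
\newcommand{\proof}{\noindent{\it Proof.}\enspace}
\newcommand{\qed}{\nobreak\hfill$\blacksquare$\par\medskip}
\newcommand{\sep}{\par\medskip\centerline{------ $\circ$ ------}\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\II}{\mathrm{I}}
\newcommand{\DD}{\mathrm{D}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}
\title{Shannon's Noisy-Channel Theorem\\ for Actions of Countable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the stationary, zero-error form of Shannon's channel coding theorem from the integers to all countably infinite groups. A free ergodic action can be encoded equivariantly so as to be recovered almost surely from the output of a noisy memoryless channel if and only if its Rokhlin entropy is less than the capacity of the channel.
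\end{abstract}

\noindent
{\small\textbf{2020 Mathematics Subject Classification}: 37A35, 37A15, 94A24, 60G60}

\bigskip

C.~Shannon \cite{Sh48} showed that a source whose entropy is below the capacity of a channel can be sent through it, in long blocks, with an arbitrarily small probability of error. In ergodic theory one asks for more: the encoder and the decoder should commute with the shift, and the probability of error should be zero. R.~Gray and D.~Ornstein \cite{GO76} met the first requirement. Together with R.~Dobrushin \cite{GOD80}, they met both for Bernoulli sources, and J.~Kieffer \cite{Ki81} did so for all ergodic sources. For a channel without noise, the statement is W.~Krieger's generator theorem \cite{Kr70}.

All these results concern actions of $\Z$. Their basic tools, Rokhlin's lemma and the Shannon--McMillan theorem, are not available for non-amenable groups. Nevertheless, B.~Seward \cite{Se19} extended Krieger's theorem to every countably infinite group by means of Rokhlin entropy. This leaves the problem of the noisy channel, on which we know of no earlier result for any non-amenable group. We solve it here for free ergodic actions and memoryless channels.

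Throughout, $\Gamma$ is a countably infinite group with identity $e$. An \dfn{action} is a measure-preserving action of $\Gamma$ on a standard probability space $(X,\mu)$, and ``free'' means essentially free. A \dfn{partition} is a measurable map from $X$ to a countable set. For any function $\varphi$ on a $\Gamma$-space, we write $\varphi_g(x):=\varphi(g^{-1}x)$. The \dfn{Rokhlin entropy} $h(X)$ of an ergodic action is the infimum of the Shannon entropies $\HH(\alpha)$ of the partitions $\alpha$ whose translates $\alpha_g$ generate the $\sigma$-algebra of $X$ modulo null sets.

A \dfn{channel} is a stochastic matrix $W(b|a)$ from a finite set $A$ to a finite set $B$. Its \dfn{capacity} $C$ is the maximum, over all laws of the input letter, of the mutual information between input and output. A \dfn{code} is a measurable map $k:X\to A$. Its \dfn{output} is the random element $y\in B^\Gamma$ obtained by choosing $x$ with law $\mu$ and then choosing the letters $y_g$ independently with laws $W(\cdot\,|k_g(x))$. The action \dfn{can be transmitted} over $W$ if, for some code, $x$ is almost surely equal to a measurable function of $y$.

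Let $N(W)$ be the largest number of input letters whose output laws have pairwise disjoint supports. Using only such letters shows that $C\ge\log N(W)$. We call $W$ \dfn{noisy} if $C>\log N(W)$. For instance, a channel of positive capacity is noisy as soon as some output letter can arise from every input.

\begin{theorem}\label{th:main}
Let $(X,\mu)$ be a free ergodic action of a countably infinite group, and let $W$ be a channel of capacity $C$.
\begin{itemize}
\item[(i)] If $h(X)<C$, then the action can be transmitted over $W$.
\item[(ii)] If the action can be transmitted over $W$, then $h(X)\le C$. If moreover $W$ is noisy, then $h(X)<C$.
\end{itemize}
\end{theorem}

Thus, for a noisy channel, the condition $h(X)<C$ is necessary and sufficient. For amenable $\Gamma$, the number $h(X)$ is the Kolmogorov--Sinai entropy \cite{ST16}. For a Bernoulli shift with finite base over a sofic group, it is the entropy of the base \cite{Bo10,Se19}. Soficity plays no role in our proofs.

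Part (i) comes from a statement that applies to any partition, generating or not:

\begin{theorem}\label{th:partition}
In the setting of Theorem~\ref{th:main}, let $\alpha$ be a partition with $\HH(\alpha)<C$. Then there is a code for which $\alpha(x)$ is almost surely a measurable function of the output.
\end{theorem}

The proof does not use Seward's generator theorem. Applied to the identity channel, it therefore gives another proof that a free ergodic action with $h(X)<\log n$ has an $n$-set generator. The erasure channel gives a version of this fact in which all but a random fraction of the translates are lost:

\begin{corollary}\label{cor:erasure}
Let $(X,\mu)$ be a free ergodic action, let $n\ge2$ and $0<p<1$, and let $S\subset\Gamma$ contain each element independently with probability $p$. There is an $n$-set partition $k$ such that almost surely the translates $(k_g)_{g\in S}$ generate the $\sigma$-algebra of $X$ if and only if $h(X)<p\log n$.
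\end{corollary}

If the encoder may consult an extension of the source, then capacity remains an obstruction only for amenable groups:

\begin{corollary}\label{cor:amenable}
Let $W$ be any channel of positive capacity. The group $\Gamma$ is non-amenable if and only if each of its free ergodic actions has an ergodic extension that can be transmitted over $W$.
\end{corollary}

We use the elementary properties of entropy, of mutual information $\II$ and of relative entropy $\DD$ without comment; see \cite{CT06}. Logarithms are natural, and $\HH_2(t):=-t\log t-(1-t)\log(1-t)$.

\sep

It is convenient to make the noise explicit. Let $\xi=(\xi_g)_{g\in\Gamma}$ be independent uniform variables in $[0,1]$, independent of $x$. Fix a map $w:A\times[0,1]\to B$ such that $w(a,\xi_e)$ has law $W(\cdot\,|a)$. The output of a code $k$ is then $y_g=w(k_g(x),\xi_g)$. The group acts on configurations by $(g^{-1}y)_{g'}=y_{gg'}$, and we refer to its elements as sites.

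A \dfn{partial code} is a measurable map $k:X\to A\cup\{*\}$, where $*$ stands for a letter that has not been chosen yet. Its \dfn{reserve} is $\mu(k=*)$. A partial code $k'$ \dfn{extends} $k$ if $k'=k$ on $\{k\ne*\}$. Given $(x,\xi)$, a configuration $y\in B^\Gamma$ is \dfn{admissible} for $k$ if $y_g=w(k_g(x),\xi_g)$ whenever $k_g(x)\neq*$.

A \dfn{decoder} for a finite partition $\beta$ is a map $d$ from $B^\Gamma$ to the set of values of $\beta$ that depends on finitely many coordinates. We say that $(k,d)$ \dfn{fails} at $g$ if $d_g(y)\ne\beta_g(x)$ for \emph{some} admissible $y$. The probability of this event does not depend on $g$, and we denote it by $\err(k,d,\beta)$. Extending $k$ shrinks the set of admissible configurations, so it cannot increase the error. The requirement that decoding should work however the reserve is filled is modelled on the pre-partitions of \cite[Sect.~2]{Se19}.

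\sep

\bigskip
\noindent
\textbf{\large Proofs}

\medskip

We build the code of Theorem~\ref{th:partition} in stages. Each stage spends most of the reserve to correct the errors left by the previous ones. Within a stage we use Shannon's random codewords and, as in \cite{GO76,GOD80}, a synchronization word that tells the decoder where the blocks are. The blocks themselves are made of widely scattered random elements of $\Gamma$. Along such elements, every ergodic action looks like an independent sequence:

\begin{lemma}\label{lem:spread}
There are probability measures $\nu_n$ on $\Gamma$ with $\max_g\nu_n(g)\to0$ that have the following property. Let $P$ be a finite partition of an ergodic action $(X,\mu)$, and fix $L\ge1$. If $x\sim\mu$ and $z_1,\dots,z_L\sim\nu_n$ are independent, then $(P_{z_i}(x))_{i\le L}$ converges in law, as $n\to\infty$, to $L$ independent copies of $P(x)$.
\end{lemma}

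\proof
Let $\nu$ be a symmetric probability measure of full support with $\nu(e)\ge1/2$, and let $\nu_n$ be its $n$th convolution power. In any unitary representation, $\nu$ acts as a positive contraction whose fixed vectors are the $\Gamma$-invariant ones. By the spectral theorem, $\nu_n$ converges strongly to the projection onto these vectors. In $\ell^2(\Gamma)$ this gives $\|\nu_n\|_2\to0$. In $L^2(X)$ it gives $\sum_g\nu_n(g)\varphi_g\to\int\varphi\,d\mu$. Hence, for bounded functions $\varphi^1,\dots,\varphi^L$,
\[
\E\prod_i\varphi^i_{z_i}(x)=\int\prod_i\Big(\sum_g\nu_n(g)\varphi^i_g\Big)\,d\mu\longrightarrow\prod_i\int\varphi^i\,d\mu .
\]
\qed

The next lemma lets the encoder toss independent coins. It is a form of the theorem of Ab\'ert and Weiss \cite{AW13}, as strengthened by Tucker-Drob \cite{TD15}. We recall the argument.

\begin{lemma}\label{lem:coins}
Let $Y$ be a free factor of an action $(X,\mu)$, possibly $X$ itself. Let $P$ be a finite partition of $X$, let $E\subset\Gamma$ be finite, and let $\Omega$ be a finite probability space. Then there are $Y$-measurable maps $\omega:X\to\Omega$ for which the law of $\big(P(x),(\omega_g(x))_{g\in E}\big)$ is arbitrarily close to the product of the law of $P(x)$ and the product measure on $\Omega^E$.
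\end{lemma}

\proof
Take an increasing sequence of finite partitions $Q^j$ of $Y$ that separates points. Define a random map $\omega$ by labelling the atoms of $Q^j$ with independent samples from $\Omega$. Since $Y$ is free and $\Gamma$ is infinite, $Y$ has no atoms. So if $x,x'\sim\mu$ are independent, the $2|E|$ points $g^{-1}x$, $g^{-1}x'$ ($g\in E$) lie in distinct atoms of $Q^j$ with probability tending to $1$ as $j\to\infty$.

Fix an atom $P_0$ of $P$ and a pattern $z\in\Omega^E$ of probability $\PP(z)$. By the above, the random variable $\mu\{x\in P_0:(\omega_g(x))_{g\in E}=z\}$ has mean tending to $\mu(P_0)\PP(z)$ and second moment tending to the square of this number. It therefore converges in probability. As there are finitely many pairs $(P_0,z)$, the lemma follows.
\qed

\sep

Assume that $C>0$. Fix an input law $p$ that achieves the capacity, and let $q(b):=\sum_ap(a)W(b|a)$. Until the end of the proof of Theorem~\ref{th:partition}, we discard the letters with $p(a)=0$ or $q(b)=0$.

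The decoder will not know which sites belong to the reserve. It treats the letters already written as further noise, and we need a rate at which information can still be sent in this way. For $0<\lambda<1$, define
\[
f_\lambda(a,b):=\log\Big(1-\lambda+\lambda\,\frac{W(b|a)}{q(b)}\Big).
\]
Then $\sum_ap(a)\exp f_\lambda(a,b)=1$ for every $b$. By Markov's inequality, if $a_1,\dots,a_n$ are independent with law $p$ and $b_1,\dots,b_n$ are fixed, then
\begin{equation}\label{eq:markov}
\PP\Big(\sum_if_\lambda(a_i,b_i)\ge T\Big)\le \exp(-T)\qquad\text{for every }T.
\end{equation}
Put
\[
J_1(\lambda):=\sum_{a,b}p(a)W(b|a)f_\lambda(a,b),\qquad
J_0(\lambda):=\min_b\sum_ap(a)f_\lambda(a,b),
\]
and, for $0<r\le1$,
\[
\kappa(r):=\sup_{0<\lambda<1}\big(rJ_1(\lambda)+(1-r)J_0(\lambda)\big).
\]

\begin{lemma}\label{lem:kappa}
The function $\kappa$ is positive and non-decreasing, and $\kappa(1)\ge C$.
\end{lemma}

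\proof
As $\lambda\to1$, we have $J_1(\lambda)\to C$. As $\lambda\to0$, we have $J_0(\lambda)=O(\lambda^2)$ and
\[
J_1(\lambda)=\lambda\sum_{a,b}p(a)q(b)\Big(\frac{W(b|a)}{q(b)}-1\Big)^2+O(\lambda^2).
\]
The sum is positive because $C>0$, so $\kappa(r)>0$. By Jensen's inequality, $J_0\le0$. Whenever $rJ_1+(1-r)J_0$ is positive, we thus have $J_1>0\ge J_0$, and the expression increases with $r$.
\qed

\sep

For a partition $\beta$ with $|\beta|<\infty$ values and for $0<\epsilon<1/8$, put
\[
\Delta_\beta(\epsilon):=\HH_2(4\epsilon)+4\epsilon\log|\beta| .
\]
Among the words of length $n$ in the values of $\beta$, a Hamming ball of radius $4\epsilon n$ has at most $\exp(n\Delta_\beta(\epsilon))$ elements.

The following proposition carries out one stage. It is essential that the new error $\epsilon'$ can be chosen after the lower bound on the new reserve is known.

\begin{proposition}\label{prop:stage}
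Let $(X,\mu)$ be free and ergodic, let $k$ be a partial code with reserve $r>0$, and let $0<R<\kappa(r)$. There is $\theta\in(0,1)$ with the following property. Suppose that $\beta$ and $\beta'$ are finite partitions, that $\beta'$ refines $\beta$, and that a decoder $d$ and a number $\epsilon\in(0,1/8)$ satisfy
\[
\err(k,d,\beta)\le\epsilon,\qquad \HH(\beta'|\beta)+\Delta_\beta(\epsilon)<R .
\]
Then for every $\epsilon'>0$ there are an extension $k'$ of $k$ with reserve at least $\theta r/2$ and a decoder $d'$ with $\err(k',d',\beta')\le\epsilon'$.
\end{proposition}

\proof
Choose $\lambda$ with $J:=rJ_1(\lambda)+(1-r)J_0(\lambda)>R$, and set
\[
f:=f_\lambda,\qquad M:=\max|f|,\qquad \eta:=\frac{J-R}4,\qquad \theta:=\frac{\eta}{12M}.
\]
Note that $\eta<J/4\le M/4$. Now let $\beta,\beta',d,\epsilon,\epsilon'$ be given. Choose $\Lambda\ge1$ with $\exp(-\Lambda)<\epsilon'/4$. For a small $\rho>0$, to be fixed at the end, put
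\[
\ell:=\lfloor\theta/\rho\rfloor,\qquad L:=\lceil\Lambda/\rho\rceil .
\]

Let $U$ be the set of values that $\beta'$ takes with positive probability. For $u\in U$, let $\bar u$ be the corresponding value of $\beta$, and let $\pi(u):=\mu(\beta'=u\,|\,\beta=\bar u)$. A \dfn{message} is a word $u\in U^I$ indexed by a non-empty set $I\subset\{1,\dots,L\}$. We write $\bar u:=(\bar u_i)_{i\in I}$, and we call $u$ \dfn{typical} if
\[
\prod_{i\in I}\pi(u_i)\ge\exp\big(-(R-\Delta_\beta(\epsilon))|I|\big).
\]
These products add up to $1$ over the messages with a given $\bar u$. So at most $\exp((R-\Delta_\beta(\epsilon))|I|)$ typical messages have the same $\bar u$.

A \dfn{design} consists of elements $s_1,\dots,s_\ell,t_1,\dots,t_L$ of $\Gamma$, a synchronization word $\sigma\in A^\ell$, and a codeword $c(u)\in A^I$ for every message $u\in U^I$. To each design we attach an encoder, which uses coins, and a decoder.

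\medskip
\noindent\emph{The encoder.}
Make each site a \dfn{marker} with probability $\rho$, and \dfn{hold} each site with probability $\theta$. All these choices are independent of each other and of $(x,\xi)$.

If one of the sites $gt_1^{-1},\dots,gt_L^{-1}$ is a marker, let $i(g)$ be the least index for which this happens, and let $m(g):=gt_{i(g)}^{-1}$. For a marker $m$, put
\[
I_m:=\{i\le L:\ mt_it_j^{-1}\text{ is not a marker for any }j<i\},\qquad
u^m:=\big(\beta'_{mt_i}(x)\big)_{i\in I_m}.
\]
Then $1\in I_m$. The sites $mt_i$ with $i\in I_m$ are exactly the sites $g$ with $m(g)=m$, and $i(mt_i)=i$ for them. They form the block of $m$.

The new letter at a site $g$ is given by the first of the following rules that applies.
\begin{enumerate}
\item If $k_g(x)\ne*$, keep $k_g(x)$.
\item If $g$ is held, leave $*$.
\item If $gs_i^{-1}$ is a marker for some $i$, write $\sigma_i$ for the least such $i$.
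\item If $m(g)$ is defined, write the letter of index $i(g)$ of $c(u^{m(g)})$.
\item Otherwise, write a fixed letter of $A$.
\end{enumerate}
These rules commute with left translations. For the rest of the proof, ``admissible'' refers to the new letters. Every admissible configuration is also admissible for $k$.

\medskip
\noindent\emph{The decoder.}
Given $y$, declare a site $g$ to be a marker if
\[
\sum_{i\le\ell}f(\sigma_i,y_{gs_i})>J\ell/2 .
\]
From the declared markers, compute $i(e)$, $m:=m(e)$ and $I:=I_m$. Apply the old decoder to get the word $v:=(d_{mt_i}(y))_{i\in I}$. Let $\LL(v)$ be the list of typical messages $u\in U^I$ such that $\bar u$ and $v$ differ in at most $2\epsilon|I|$ places. Choose a message $u\in\LL(v)$ with the largest \dfn{score}
\[
\sum_{i\in I}f\big(c(u)_i,y_{mt_i}\big),
\]
and put $d'(y):=u_{i(e)}$. If one of these steps is impossible, $d'$ returns a fixed value.

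\medskip
\noindent\emph{The two kinds of error.}
For a fixed design, let $p_1$ be the probability that some admissible $y$ leads to a wrong declaration at $e$. Let $p_2$ be the conditional probability, given that $e$ is a marker, that for some admissible $y$ the message $u^e$ is not the unique element of $\LL(v)$ with the largest score. Here $v$ and the scores are computed with $m=e$ and with the true set $I_e$.

The decoder returns $\beta'(x)$ provided that $m(e)$ is defined, that the declarations at all sites $t_l^{-1}t_it_j^{-1}$ are right, and that the message of each marker among the $t_l^{-1}$ is identified. By invariance, its probability of failure is at most
\begin{equation}\label{eq:total}
(1-\rho)^L+L^3p_1+L\rho\,p_2\ \le\ \epsilon'/4+L^3p_1+(\Lambda+1)p_2 .
\end{equation}

\medskip
\noindent\emph{A random design.}
Choose the $s_i$ and $t_i$ with the law $\nu_n$ of Lemma~\ref{lem:spread}, and all letters of $\sigma$ and of the codewords with law $p$, everything being independent. We first let $n\to\infty$ with $\rho$ fixed.

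Let $F\ni e$ be a finite set containing the coordinates on which $d$ depends. Write $z_1,\dots,z_{\ell+L}$ for the list $s_1,\dots,s_\ell,t_1,\dots,t_L$. Call this list \dfn{generic} if the sets $z_iF$ are pairwise disjoint and if $z_iz_j^{-1}\ne z_{i'}z_{j'}^{-1}$ whenever $\{i,j\}$ and $\{i',j'\}$ are different two-element sets. In each of the finitely many forbidden equations, some variable occurs exactly once. Each equation thus has probability at most $\max\nu_n$, and the list is generic with probability tending to $1$.

The \dfn{type} of a site $g$ is
\[
\tau_g:=\big(\beta'_g(x),\ (k_{gg'}(x),\xi_{gg'})_{g'\in F}\big).
\]
It determines whether the old pair $(k,d)$ fails at $g$. For a generic list, the types $\tau_{z_i}$ involve disjoint sets of noise variables. Applying Lemma~\ref{lem:spread} to the partition $(\beta',(k_{g'})_{g'\in F})$, we obtain:
\begin{equation}\label{eq:types}
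(\tau_{z_i})_i\text{ converges in total variation to independent copies of }\tau_e .
\end{equation}

For $a\in A$, let $o_g(a)$ be $w(a,\xi_g)$ if $k_g(x)=*$, and $w(k_g(x),\xi_g)$ otherwise. This is the output at $g$ when we attempt to write $a$ there. It is a function of $a$ and $\tau_g$. If $a$ has law $p$ and is independent of $\tau_e$, then
\begin{equation}\label{eq:mean}
\E f\big(a,o_e(a)\big)\ \ge\ rJ_1(\lambda)+(1-r)J_0(\lambda)=J .
\end{equation}

\medskip
\noindent\emph{The estimate of $p_1$.}
Call an index $i\le\ell$ \dfn{spoiled} if $s_i$ is held or if $s_is_j^{-1}$ is a marker for some $j\ne i$. The number of spoiled indices is at most
\[
Z:=\sum_i\mathbf 1\{s_i\text{ is held}\}+\sum_{i\ne j}\mathbf 1\{s_is_j^{-1}\text{ is a marker}\}.
\]
Given a generic list, $Z$ is a sum of independent indicators with coefficients $1$ or $2$, and its mean is at most $\theta\ell+\rho\ell^2\le2\theta\ell$. Since $\exp(t/2)-1\le t$ for $t=1,2$, we get $\E\exp(Z/2)\le\exp(2\theta\ell)$. Hence $Z\le6\theta\ell$ except with probability at most $\exp(-\theta\ell)$.

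Suppose that $e$ is a marker. For unspoiled $i$, every admissible $y$ has $y_{s_i}=o_{s_i}(\sigma_i)$. By (\ref{eq:types}), (\ref{eq:mean}) and Hoeffding's inequality,
\[
\limsup_{n\to\infty}\PP\Big(\sum_{i\le\ell}f\big(\sigma_i,o_{s_i}(\sigma_i)\big)\le 3J\ell/4\Big)\le\exp\Big(-\frac{J^2\ell}{32M^2}\Big).
\]
If $Z\le6\theta\ell$, the spoiled indices change this sum by at most $12M\theta\ell=\eta\ell<J\ell/4$. Outside the two exceptional events, $e$ is therefore declared a marker.

Suppose that $e$ is not a marker. For unspoiled $i$, the letter at $s_i$ comes from rule 1, 4 or 5. So neither the set of unspoiled indices nor the outputs $y_{s_i}$ at these indices depend on $\sigma$. Condition on everything except $\sigma$. By (\ref{eq:markov}), the sum of $f(\sigma_i,y_{s_i})$ over the unspoiled indices is less than $J\ell/4$, except with probability at most $\exp(-J\ell/4)$. If $Z\le6\theta\ell$, the other indices contribute at most $6M\theta\ell<J\ell/4$, and $e$ is not declared a marker.

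Altogether, for some $c_0>0$ that does not depend on $\rho$,
\begin{equation}\label{eq:p1}
\limsup_{n\to\infty}\E p_1\le3\exp(-c_0\ell).
\end{equation}

\medskip
\noindent\emph{The estimate of $p_2$.}
Condition on $e$ being a marker, and write $I:=I_e$ and $u:=u^e$. Now call $i\le L$ spoiled if $t_i$ is held or if $t_is_j^{-1}$ is a marker for some $j\le\ell$. For unspoiled $i\in I$, every admissible $y$ has
\[
y_{t_i}=y_i^\circ:=o_{t_i}\big(c(u)_i\big).
\]

For a generic list, the elements $t_it_j^{-1}$ ($j<i$) and $t_is_j^{-1}$ are all distinct and different from $e$. Given such a list, the $2L$ events $\{i\in I\}$ and $\{i\text{ is spoiled}\}$ are therefore independent. Their probabilities are $(1-\rho)^{i-1}$ and $1-(1-\theta)(1-\rho)^\ell\le2\theta$, whatever the list, and they are independent of $x$, $\xi$ and the codewords. By (\ref{eq:types}), up to an error in total variation that tends to $0$ as $n\to\infty$, we may thus treat $I$, the set of spoiled indices, the types $\tau_{t_1},\dots,\tau_{t_L}$ and the codewords as mutually independent, each type having the law of $\tau_e$. We work with this limiting law.

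The mean of $|I|$ is $(1-(1-\rho)^L)/\rho\ge1/(2\rho)$, and its variance is at most its mean. So $|I|\to\infty$ in probability as $\rho\to0$. The message $u$ is a function of $I$ and the types. Given these, the letters of $c(u)$ are independent with law $p$. By Chebyshev's inequality, applied conditionally on $I$, the following four events have probability tending to $1$ as $\rho\to0$:
\begin{itemize}
\item[(a)] at most $3\theta|I|$ elements of $I$ are spoiled;
\item[(b)] $(k,d)$ fails at $t_i$ for at most $2\epsilon|I|$ elements $i\in I$;
\item[(c)] $u$ is typical;
\item[(d)] $\sum_{i\in I}f(c(u)_i,y_i^\circ)>(J-\eta)|I|$.
\end{itemize}
For (c) we used that $-\log\pi(u_i)$ has mean $\HH(\beta'|\beta)<R-\Delta_\beta(\epsilon)$, and for (d) we used (\ref{eq:mean}).

Let $\LL^*$ be the set of typical messages $u'\in U^I$ such that $\bar u'$ and $\bar u$ differ in at most $4\epsilon|I|$ places. Then $|\LL^*|\le\exp(R|I|)$. Condition on $I$, the types and $c(u)$. This determines $\LL^*$ and $y^\circ$, while every other codeword still has independent letters of law $p$. By (\ref{eq:markov}), except with conditional probability at most $\exp(-\eta|I|)$, we also have
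\begin{itemize}
\item[(e)] $\sum_{i\in I}f(c(u')_i,y_i^\circ)<(R+\eta)|I|$ for all $u'\in\LL^*\setminus\{u\}$.
\end{itemize}

Assume (a)--(e), and let $y$ be any admissible configuration. By (b), the words $v$ and $\bar u$ differ in at most $2\epsilon|I|$ places. With (c), this gives $u\in\LL(v)\subset\LL^*$. By (a), the score of any message differs from its value for $y^\circ$ by at most $6M\theta|I|=\eta|I|/2$. Since $J=R+4\eta$, it follows from (d) and (e) that $u$ has a strictly larger score than every other element of $\LL(v)$. Thus
\begin{equation}\label{eq:p2}
\lim_{\rho\to0}\ \limsup_{n\to\infty}\E p_2=0 .
\end{equation}

\medskip
\noindent\emph{Conclusion.}
As $\rho\to0$, we have $L^3\exp(-c_0\ell)\to0$. By (\ref{eq:p1}) and (\ref{eq:p2}), we can choose $\rho$, then $n$, and then a single design for which the bound (\ref{eq:total}) is less than $\epsilon'/2$. The new letter at $e$ is $*$ with probability $\theta r$.

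It remains to remove the coins. Let $\omega_g\in\{0,1\}^2$ record whether $g$ is a marker and whether it is held. For a suitable finite partition $P$ of $X$ and finite set $E\subset\Gamma$, both the new letter at $e$ and the event that $d'$ fails at $e$ are determined by $P(x)$, $(\omega_g)_{g\in E}$ and $\xi$. Replace $\omega_g$ by $\omega_g(x)$, where the map $\omega$ is given by Lemma~\ref{lem:coins}. The new letter at $e$ becomes a function $k'(x)$, and the new letter at $g$ becomes $k'_g(x)$. The partial code $k'$ extends $k$, and the two probabilities above change as little as we wish.
\qed

\sep

\noindent{\it Proof of Theorem~\ref{th:partition}.}\enspace
Enumerate the values of $\alpha$, and let $\alpha^{(j)}$ be obtained by merging all but the first $j$ of them. Since $\HH(\alpha)<\infty$, we have $\HH(\alpha|\alpha^{(j)})\to0$. We construct successive extensions $k^n$ with reserves $r_n>0$, increasingly fine partitions $\beta^n=\alpha^{(j_n)}$ with $j_n\ge n$, decoders $d^n$ and numbers $0<\epsilon_n<2^{-n-3}$ such that
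\begin{equation}\label{eq:induction}
\err(k^n,d^n,\beta^n)\le\epsilon_n,\qquad \HH(\alpha|\beta^n)+\Delta_{\beta^n}(\epsilon_n)<\kappa(r_n).
\end{equation}
Start with $k^0\equiv*$, the trivial partition $\beta^0$ and the constant decoder. As $\HH(\alpha)<C\le\kappa(1)$, any small $\epsilon_0$ will do.

Given (\ref{eq:induction}), choose $R$ strictly between the two sides of the second inequality, and take $\theta$ from Proposition~\ref{prop:stage}. By Lemma~\ref{lem:kappa}, $\kappa(\theta r_n/2)>0$. So we can choose first $\beta^{n+1}$ and then $\epsilon_{n+1}$ with
\[
\HH(\alpha|\beta^{n+1})+\Delta_{\beta^{n+1}}(\epsilon_{n+1})<\kappa(\theta r_n/2).
\]
Since $\HH(\beta^{n+1}|\beta^n)\le\HH(\alpha|\beta^n)$, the proposition applies with $\beta'=\beta^{n+1}$ and $\epsilon'=\epsilon_{n+1}$. It yields $k^{n+1}$ and $d^{n+1}$, and (\ref{eq:induction}) holds for $n+1$ because $\kappa$ is non-decreasing.

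Let $k$ be a code that extends every $k^n$, and let $y$ be its output. Then $y$ is admissible for every $k^n$, so $\PP(d^n(y)\ne\beta^n(x))\le\epsilon_n$. By the Borel--Cantelli lemma, almost surely $d^n(y)=\beta^n(x)$ for all large $n$. This determines $\alpha(x)$.
\qed

By invariance, the same output determines every $\alpha_g(x)$. If $h(X)<C$, we may take $\alpha$ to be generating, and Theorem~\ref{th:main}~(i) follows.
\qed

\sep

For the converse, we simulate the channel by a noiseless one whose two ends share independent random labels. That shared labels do not lower Rokhlin entropy is a result of Seward \cite[Cor.~1.3]{Se16}. We include a proof of the case that we need. Let $\zeta=(\zeta_g)_{g\in\Gamma}$ be independent uniform labels in $[0,1]^{\mathbb N}$, independent of $x$.

\begin{lemma}\label{lem:shared}
Let $(X,\mu)$ be free and ergodic, with a finite generating partition $k:X\to A$. Let $\gamma$ be a function of $(x,\zeta)$ with countably many values. If $k(x)$ is almost surely a function of $(\gamma_g)_{g\in\Gamma}$ and $\zeta$, then $h(X)\le\HH(\gamma)$.
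\end{lemma}

\proof
We may assume that $\HH(\gamma)<\infty$. Let $0<\epsilon<1/2$. With probability more than $1-\epsilon$, the letter $k(x)$ equals a function $\Phi$ of finitely many of the variables $\gamma'_g$ and $\omega_g$. Here $\gamma'$ is a finite coarsening of $\gamma$, and $\omega_g$ is the atom containing $\zeta_g$ in some finite partition of $[0,1]^{\mathbb N}$. After refining that partition and changing $\gamma'$ on a set of small measure, we may assume that $\gamma'$ depends only on a finite partition of $X$ and on finitely many $\omega_g$, that $\HH(\gamma')<\HH(\gamma)+\epsilon$, and that $\Phi$ still errs with probability less than $\epsilon$.

By a theorem of Seward and Tucker-Drob \cite{ST16}, a free ergodic action has free factors generated by partitions of arbitrarily small entropy. Let $Y$ be such a factor, generated by $\chi$ with $\HH(\chi)<\epsilon$. By Lemma~\ref{lem:coins}, we can replace the $\omega_g$ by the translates of a $Y$-measurable map and keep both strict inequalities. Then $\gamma'$ and $\Phi$ become functions on $X$. Let $\chi'$ equal $k$ where $\Phi\ne k$, and a new symbol elsewhere. The partition $(\gamma',\chi,\chi')$ is generating, so
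\[
h(X)\le\HH(\gamma)+2\epsilon+\HH_2(\epsilon)+\epsilon\log|A| .
\]
Now let $\epsilon\to0$.
\qed

That a channel can be simulated at the rate of its capacity is the ``reverse Shannon theorem'' of \cite{BSST02}. We use a crude form of the one-shot version in \cite{HJMR10}.

\begin{lemma}\label{lem:simulate}
For every $\delta>0$ there are a probability vector $\varpi$ on the positive integers and a constant $c_\delta$ with the following property. Let $P\ll Q$ be probability measures on a finite set, and let $Z_1,Z_2,\dots$ be independent with law $Q$. Using additional independent randomness, one can choose an index $j$ such that $Z_j$ has law $P$ and
\[
\E[-\log\varpi(j)]\le(1+\delta)^2\,\DD(P\|Q)+c_\delta .
\]
\end{lemma}

\proof
Define the level of a point $b$ in the support of $P$ to be $\lceil\log^+(P(b)/Q(b))\rceil$. Let $\pi_l$ be the $P$-measure of level $l$, and draw $l$ with law $\pi$. Accept $Z_i$ with probability $\exp(-l)P(Z_i)/Q(Z_i)$ if it has level $l$, and reject it otherwise. Let $j$ be the first accepted index. Given $l$, the law of $Z_j$ is $P$ conditioned on level $l$, so $Z_j$ has law $P$.

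Given $l$, the mean of $j$ is $\exp(l)/\pi_l$. Hence $\E\log j\le\E l+\HH(\pi)$. Comparison with a geometric law gives $\HH(\pi)\le\delta\,\E l-\log(1-\exp(-\delta))$. Also $\E l\le\DD(P\|Q)+2$, because $\sum_bP(b)\log^+(Q(b)/P(b))\le1$. It now suffices to take $\varpi(j)$ proportional to $j^{-1-\delta}$.
\qed

\begin{proposition}\label{prop:converse}
Suppose that a code $k$, with output $y$, transmits the free ergodic action $(X,\mu)$. For every finite set $K\ni e$, writing $y_K:=(y_g)_{g\in K}$, we have
\[
h(X)\ \le\ \II\big(k(x);y_e\big)-\frac{|K|\,\HH(y_e)-\HH(y_K)}{|KK^{-1}|}.
\]
\end{proposition}

\proof
The point $x$ is a function of $(k_g(x))_{g\in\Gamma}$ and of the independent noise $\xi$. By Fubini's theorem, $k$ is generating.

We first tile $\Gamma$, using only the first coordinates of the labels $\zeta_g$. Call $g$ a centre if its first coordinate is the smallest in $gKK^{-1}$. This has probability $\vartheta:=1/|KK^{-1}|$. The sets $gK$, for $g$ a centre, are pairwise disjoint. These sets and the remaining singletons are the \dfn{tiles}.

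Fix $n\ge2$. A countable Borel equivalence relation with infinite classes has a Borel subrelation whose classes have $n$ elements \cite[Prop.~7.4]{KM04}. Since the Bernoulli shift is free, we can therefore gather the tiles into \dfn{blocks} of $n$ tiles each, and choose a site in each block as its \dfn{root}, in a measurable and equivariant way that again uses only the first coordinates.

For a block $S$, let $P_S:=\bigotimes_{g\in S}W(\cdot\,|k_g(x))$. Let $Q_S$ be the product, over the tiles $T\subset S$, of the unconditional laws of $y_T$. Almost surely $P_S\ll Q_S$. Translate the root to $e$ and apply Lemma~\ref{lem:simulate}, taking the sequence $(Z_i)$ and the additional randomness from the unused coordinates of the label of the root. The sequence $(Z_i)$ then depends only on $\zeta$. Let $\gamma$ be the chosen index if $e$ is a root, and $0$ otherwise.

The words $Z_j$ chosen in the various blocks form a configuration $y'\in B^\Gamma$, which is a function of $\zeta$ and $(\gamma_g)_{g\in\Gamma}$. Given $x$ and the first coordinates, these words are independent with laws $P_S$. So $(x,y')$ has the same law as $(x,y)$, and $x$ is a function of $y'$. Lemma~\ref{lem:shared} gives $h(X)\le\HH(\gamma)$.

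Each block has at least $n$ sites, so by mass transport $e$ is a root with probability at most $1/n$. With $S$ denoting the block of $e$, we get
\[
\HH(\gamma)\le\HH_2(1/n)+\frac{c_\delta}n+(1+\delta)^2\,\E\big[\DD(P_S\|Q_S)\,;\ e\text{ is a root}\big].
\]
The relative entropy is a sum over the tiles of $S$. As $x$ is independent of the tiling, the term of a tile $T$ has mean $\II(x;y_T)$ with respect to $x$. By mass transport again, the last expectation equals
\[
\vartheta\,\II(x;y_K)+(1-\vartheta|K|)\,\II(x;y_e).
\]
Finally, $\II(x;y_e)=\II(k(x);y_e)$ and $\II(x;y_K)=\HH(y_K)-|K|\,\HH(y_e|k(x))$. Substitute these values, let $n\to\infty$, and then let $\delta\to0$.
\qed

\sep

\noindent{\it Proof of Theorem~\ref{th:main}~(ii).}\enspace
Proposition~\ref{prop:converse} with $K=\{e\}$ gives $h(X)\le\II(k(x);y_e)\le C$.

Suppose that $h(X)=C$. Then $\II(k(x);y_e)=C$, and the proposition forces $\HH(y_K)=|K|\,\HH(y_e)$ for every $K$. In other words, the output letters are independent. Write $a:=k(x)$ and $\check y:=(y_g)_{g\ne e}$. Since $\xi_e$ is independent of $(a,\check y)$, we obtain
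\[
C=\HH(y_e)-\HH(y_e|a)=\HH(y_e|\check y)-\HH(y_e|a,\check y)=\II(a;y_e|\check y)\le\HH(a|\check y).
\]
Given $\check y$, the letter $a$ is almost surely a function of $y_e$, while $y_e$ is obtained by sending $a$ through $W$. So the values of $a$ that have positive conditional probability have output laws with pairwise disjoint supports. There are at most $N(W)$ of them. Hence $C\le\log N(W)$, and $W$ is not noisy.
\qed

\sep

\noindent{\it Proof of Corollary~\ref{cor:erasure}.}\enspace
Consider the channel with $n$ input letters that delivers its input with probability $p$ and an erasure symbol otherwise. It has $C=p\log n$ and $N(W)=1$, so it is noisy. The output of a code $k$ amounts to the set $S$, which is independent of $x$, together with $(k_g(x))_{g\in S}$. The conditional law of $x$ given the output is thus its conditional law given $(k_g(x))_{g\in S}$, with $S$ held fixed. It is almost surely a point mass if and only if these translates generate for almost every $S$. Now apply Theorem~\ref{th:main}.
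\qed

\sep

\noindent{\it Proof of Corollary~\ref{cor:amenable}.}\enspace
L.~Bowen proved that every free ergodic action of a non-amenable group is a factor of a free ergodic action of Rokhlin entropy zero (\cite[Th.~1.2]{Bo16}; see also \cite[Sect.~5.3]{Bo20}). By Theorem~\ref{th:main}~(i), this extension can be transmitted.

If $\Gamma$ is amenable, the Rokhlin entropy of a free ergodic action is its Kolmogorov--Sinai entropy \cite{ST16}, which does not decrease under extensions. By Theorem~\ref{th:main}~(ii), no ergodic extension of a Bernoulli shift of entropy greater than $C$ can be transmitted.
\qed

\sep

The strict inequality in Theorem~\ref{th:main}~(ii) requires some noise. The identity channel on $n$ letters transmits the uniform Bernoulli shift on $n$ letters, whose Rokhlin entropy is $\log n$ when $\Gamma$ is sofic.

In two respects the earlier theorems are more general than ours. Kieffer's theorem for $\Z$ allows channels with memory, which we have not treated. Seward's noiseless theorem allows actions that are not free. In the presence of noise, freeness cannot simply be dropped. For example, let $\Z\times\Z/2\Z$ act through a Bernoulli shift of $\Z$. Every letter is then sent twice, so the binary erasure channel of capacity $p\log2$ transmits all such actions of entropy less than $(2p-p^2)\log2$. This suggests the following.

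\medskip
\noindent\textbf{Question:} Consider an ergodic action whose stabilizers have finite order $n$. Is the threshold for its transmission over $W$ the capacity of the channel $a\mapsto W(\cdot\,|a)^{\otimes n}$?

\end{document}
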